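\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=72pt]{geometry}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\calE}{\mathcal E}
\newcommand{\calN}{\mathcal N}
\newcommand{\calT}{\mathcal T}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title[Small zeros and representation numbers of quadratic forms]{On small zeros and representation numbers of integral quadratic forms in at least five variables}
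\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be a non-singular integral quadratic form of signature $(r,s)$ in $d\ge5$ variables. We prove that a symmetric convex body on which $\abs{Q}\le N$ contains a non-trivial integral zero of $Q$ once its volume exceeds a constant times $N^{\max(r,s,4)/2+\eps}$. The exponent is optimal, and this determines the true exponent in the theorems of Cassels and Schlickewei for every signature. For forms of height $H$ whose rank drops by at most two at each place, we also prove the Hardy--Littlewood formula in boxes of side $R$ with error $O((HR)^\eps R^{\max(d/2,d-4)})$, which is sharp for $d\ge8$. The forms need not be diagonal. Both results come from a mean value estimate for quadratic Weyl sums, obtained by averaging over the Hecke correspondences at many primes at once.
\end{abstract}

\maketitle

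\section{Introduction}
\noindent By Meyer's theorem, an indefinite integral quadratic form in $d\ge5$ variables has a non-trivial integral zero. Bounds for the least such zero go back to Cassels \cite{Cas55}. They are also the arithmetic input to the effective versions of the Oppenheim conjecture proved by Birch and Davenport \cite{BD58}, by Buterus, G\"otze and Hille \cite{BGH22}, and by these three authors with Margulis \cite{BGHM22}. The exponents in those works depend on the exponent available for integral forms, which has been known to be correct only if $d=5$ or if the signature is unbalanced. In this paper we determine it for all signatures. The method also counts the solutions of a quadratic equation, with an error term that is essentially independent of the coefficients.

Throughout, an integral form is written $Q[m]=m^TQm$, where $Q$ is a symmetric integer matrix. Its height $H$ is the largest absolute value of an entry of $Q$.

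\subsection{The Results of Cassels and Schlickewei}
Cassels showed that an isotropic form has a zero with $0<\norm{m}\ll H^{(d-1)/2}$. Schlickewei \cite{Sch85} improved the exponent to $(d-d_0)/2d_0$, where $d_0$ is the dimension of a maximal rational isotropic subspace. For a non-singular form of signature $(r,s)$ with $r\ge s\ge1$ and $d\ge5$ this leads to the exponent
\begin{equation}\label{eq:beta0}
\beta_0(r,s)=\begin{cases}
\frac{r}{2s}&\text{if } r\ge s+3,\\
\frac{s+2}{2(s-1)}&\text{if } r=s+1\text{ or } r=s+2,\\
\frac{s+1}{2(s-2)}&\text{if } r=s.
\end{cases}
\end{equation}
This is the exponent that \cite{BGH22} carries over to real diagonal forms.

In the other direction, Schmidt \cite{Schm85} constructed, for each signature, infinitely many forms all of whose non-trivial zeros satisfy $\norm m\gg H^{r/2s}$. So $\beta_0$ is optimal for $r\ge s+3$. It is also known to be optimal for $(3,2)$, and Schlickewei conjectured that it is optimal in general; see \cite[Remark 1.5]{BGH22}. His bound in terms of $d_0$ is best possible \cite{SS88}, so an improvement needs something other than isotropic subspaces.

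\subsection{Main Results: A Minkowski Theorem for Quadrics}
Let $\iota(Q)$ be the largest dimension of a real subspace on which $Q$ is semidefinite. For a non-singular form, $\iota(Q)=\max(r,s)$.

\begin{theorem}\label{thm:main}
Let $Q$ be an integral quadratic form in $d$ variables, let $\varrho=\max(4,\iota(Q))$ and let $\eps>0$. Let $K\subset\R^d$ be a convex body, symmetric about the origin, on which $\abs{Q[x]}\le N$, where $N\ge1$. If
\begin{equation}\label{eq:main}
\vol(K)\ge C_{d,\eps}\,N^{\varrho/2+\eps},
\end{equation}
then $K$ contains a point $m\in\Z^d\setminus\{0\}$ with $Q[m]=0$. The constant $C_{d,\eps}$ depends on $d$ and $\eps$ only.
\end{theorem}

For $\varrho=4$, condition \eqref{eq:main} corresponds to the Chevalley--Warning condition over $\mathbb F_q[T]$: there must be more than twice as many unknown digits as equations. Taking $K$ to be a cube or an ellipsoid gives the following.

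\begin{corollary}\label{cor:zeros}
Let $Q$ be a non-singular integral form of signature $(r,s)$, where $r\ge s\ge1$ and $d=r+s\ge5$. Put
\[
\beta(r,s)=\frac r{2s}\quad\text{if } r\ge4,\qquad \beta(3,3)=1,\qquad\beta(3,2)=2 .
\]
Then $Q$ has an integral zero with $0<\norm m\ll_{d,\eps}H^{\beta+\eps}$. If $Q$ is diagonal with coefficients $f_1,\dots,f_d$, then it has an integral zero with
\[
0<\abs{f_1}m_1^2+\dots+\abs{f_d}m_d^2\ll_{d,\eps}\abs{f_1\cdots f_d}^{\frac{2\beta+1}{d}+\eps}.
\]
\end{corollary}

Thus $\beta<\beta_0$ in every signature left open by Schmidt. For example, the exponent drops from $2$ to $1$ for $(4,2)$, from $5/4$ to $2/3$ for $(4,3)$, and from $5/4$ to $1/2$ for $(4,4)$.

\begin{remark}
Both $\varrho/2$ and $\beta$ are optimal for every indefinite signature with $d\ge5$. Let $q=x_1^2+x_2^2-3x_3^2-3x_4^2$, which is anisotropic. Choose a form of the given signature whose restriction to the first $\varrho$ variables is a sum of squares if $r\ge4$, and is $q$ if $r=3$. The body $[-\sqrt N,\sqrt N]^\varrho\times[-\frac12,\frac12]^{d-\varrho}$ then contains no non-trivial zero.

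For the bound $H^{\beta+\eps}$, the only signature not covered by the results quoted above is $(3,3)$. Here we take $p\,q[x]+y_1^2-2y_2^2$, with a prime $p\equiv3\pmod 8$. Every non-trivial zero has $y\ne0$ and $y\equiv0\pmod p$.
\end{remark}

Our second result counts solutions. Write $e(x)=\exp(2\pi ix)$. For a smooth, compactly supported weight $w$ on $\R^d$ put
\begin{equation}\label{eq:SGI}
\begin{gathered}
S(t)=\sum_{m\in\Z^d}w(m)e(tQ[m]),\qquad I(\xi)=\int_{\R^d}w(x)e(\xi Q[x])\dif x,\\
G(a/b)=b^{-d}\sum_{m\bmod b}e(aQ[m]/b).
\end{gathered}
\end{equation}
The singular series and the singular integral are
\[
\mathfrak S(n)=\sum_{b\ge1}\sum_{\substack{a\bmod b\\(a,b)=1}}G(a/b)e(-an/b),\qquad
\mathfrak J(n)=\int_\R I(\xi)e(-n\xi)\dif\xi .
\]

\begin{theorem}\label{thm:count}
Let $Q$ be a non-singular integral form of height $H$ in $d\ge5$ variables. Suppose that $Q$ has rank at least $d-2$ modulo every prime, and that at least $d-2$ of its eigenvalues have absolute value at least $c_0H$, where $c_0>0$. Let $w(x)=w_0(x/R)$, where $w_0\in C_c^\infty(\R^d)$ and $R\ge1$. Then for every $n\in\Z$
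\begin{equation}\label{eq:count}
\sum_{Q[m]=n}w(m)=\mathfrak S(n)\mathfrak J(n)+O\big((HR)^\eps R^{\max(d/2,\,d-4)}\big).
\end{equation}
The implied constant depends on $d$, $c_0$, $w_0$ and $\eps$ only.
\end{theorem}

The condition at the primes holds, for instance, if $\det Q$ is cube-free. For $d\le8$ the error term is the square root of the number of points in the box, up to the factor $(HR)^\eps$.

\begin{corollary}\label{cor:pos}
Let $Q$ be a positive definite integral form in $d\ge5$ variables, with odd determinant $D$ and with rank at least $d-2$ modulo every prime. Suppose that all eigenvalues of $Q$ are at least $c_0H$. Then $Q$ represents every integer
\[
n\ge C_{d,c_0,\eps}\,D^{\max(\frac2d,\frac1{d-4})+\eps}
\]
that it represents modulo $2$.
\end{corollary}

\begin{remark}
For $d\ge8$ the exponents in Theorem \ref{thm:count} and Corollary \ref{cor:pos} are optimal. Let $b$ be a multiple of $d!$, let $a=b+1$, and let $Q[m]=\sum_i(a+ib)m_i^2$. The coefficients are odd and pairwise coprime. Every value of $Q$ is a non-negative integer combination of $a$ and $b$, so $n=ab-a-b\asymp D^{2/d}$ is not represented. With $R=\sqrt b$ and a suitable weight, the main term in \eqref{eq:count} for this $n$ is $\gg R^{d-4-\eps}$.
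\end{remark}

\subsection{Related Results and Further Remarks}
For a fixed form, Heath-Brown's version of the circle method \cite{HB96} gives an asymptotic formula with a smaller power of $R$ in the error term. Browning and Dietmann \cite{BD08} made its dependence on the form explicit, at the cost of powers of $H$. For positive forms with $D\asymp H^d$ they obtained the threshold $D^{4/(d-3)+\eps}$ under a strong local solubility condition; this is the bound to compare with Corollary \ref{cor:pos}. The problem of bounding the largest exceptional integer goes back to Watson \cite{Wat60}. See \cite{KMVY26} for recent work over number fields.

The estimate of a quadratic Weyl sum by the successive minima of a lattice of rank $2d$ is due to Davenport \cite{Dav58}. G\"otze \cite{Got04} and the authors of \cite{BGHM22} averaged the resulting height function $\alpha(t)$ over $t$. The latter use the action of $\mathrm{SL}_2(\R)$, in the manner of Eskin, Margulis and Mozes \cite{EMM98}, and the critical power for this averaging is $\alpha^{2/d}$. Our argument in effect raises it to $\alpha^{4/d}$ outside an explicit set of arcs.

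Three further ideas are borrowed. The weights in our height function, which isolate a single short subspace, are those of \cite{EMM98}. The descents in Section \ref{sec:extremal} are versions of Watson's transformations \cite{Wat62}. Averaging over many primes, of which only a few can divide a given integer, is familiar from Waring's problem \cite{Vau89}.

\begin{remark}
We do not prove the analogue of Theorem \ref{thm:main} for real forms and the inequality $\abs{Q[m]}<1$. The periodicity of $S(t)$ is essential in Section \ref{sec:hecke}. We also do not know whether the $\eps$ in \eqref{eq:main} can be removed in general.
\end{remark}

\subsection{Sketch of Proof: Hecke Correspondences at Many Primes}
The sum $S(t)$ can be large only if a certain lattice, depending on $t$, has a short subspace $W$. Let $p$ be a prime of size $P$. Replacing $t$ by $\theta=pt \bmod 1$, and shrinking the box by the factor $\sqrt P$, turns $W$ into a short subspace $W'$ of the lattice at $\theta$.

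Conversely, a given $\theta$ comes from about $P^2$ points $t=(\theta+a)/p$, as both $p$ and $a$ vary. The subspace $W'$ can come from such a point only if a linear congruence $\varphi'+a\bar A\equiv0\pmod p$ holds between two matrices attached to $W'$. If these matrices are not proportional, then $p$ divides a non-zero minor. Only $O(1)$ of the $P^2$ points then qualify. This is the content of Proposition \ref{prop:hecke}.

If the matrices are proportional, then $t$ is tied to a fraction $a/b$, much as in the coupling argument of \cite{BD58,BGH22}, and $2Q$ is divisible by $b$ on a sublattice of small determinant. Under the hypotheses of Theorem \ref{thm:count} the contribution of such $t$ can be summed directly. For Theorem \ref{thm:main} we regard the sublattice as a smaller instance of the same problem. In a nearly extremal counterexample all smaller instances contribute less than the major arcs, and this gives a contradiction.

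\section{Weyl Sums and Successive Minima}\label{sec:weyl}
\noindent In this section and the next, $Q$ is any integral form in $d$ variables, $A=2Q$, and $R=(R_1,\dots,R_d)$. We assume that the entries of $A$ are at most $X$ in absolute value and that $X\ge R_1\ge\dots\ge R_d\ge1$. We fix a small $\eta>0$ and put
\[
V=R_1\cdots R_d,\qquad P=X^\eta,\qquad\Omega=5P .
\]
The number $X$ is large in terms of $d$ and $\eta$, and implied constants may depend on $d$ and $\eta$. The letter $C$ denotes constants that depend on $d$ only.

\subsection{The Height Function}
Define dual norms on $\R^d$, and a norm on $\R^{2d}$, by
\[
\abs x_R^2=\sum_i(x_i/R_i)^2,\qquad\abs y_*^2=\sum_i(R_iy_i)^2,\qquad
\norm{(x,y)}_t^2=\abs x_R^2+\abs{y-tAx}_*^2 .
\]
Let $\lambda_1\le\dots\le\lambda_{2d}$ be the successive minima of $\Z^{2d}$ for $\norm\cdot_t$. Since $A$ is symmetric,
\[
\abs{x\cdot y'-x'\cdot y}=\abs{x\cdot(y'-tAx')-x'\cdot(y-tAx)}\le\norm{(x,y)}_t\norm{(x',y')}_t .
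\]
Hence the integer vectors of norm less than $1$ span an isotropic subspace for the standard symplectic form. In particular $\lambda_{d+1}\ge1$. Put $\tau_i=\Omega^{i-d-1}$ and
\begin{equation}\label{eq:alpha}
\alpha(t)=\max_{0\le k\le d}\ \prod_{i=1}^k\frac{\tau_i}{\lambda_i}.
\end{equation}
The map $(x,y)\mapsto(x,y+Ax)$ shows that $\alpha$ has period $1$.

Let $\calN(t,u)$ be the number of integer vectors with $\norm v_t\le u$. The standard estimate $\calN(t,u)\asymp\prod_i(1+u/\lambda_i)$ gives
\begin{equation}\label{eq:N}
\alpha(t)\ll\calN(t,1)\ll V,\qquad\calN(t,u)\ll u^{2d}P^C\alpha(t)\quad(u\ge1).
\end{equation}
Here $\calN(t,1)\ll V$ holds because there are $O(V)$ choices of $x$, and $O(1)$ choices of $y$ for each.

\begin{lemma}\label{lem:weyl}
Let $w(x)=w_0(x_1/R_1,\dots,x_d/R_d)$. Then $\abs{S(t)}\ll P^CV^{1/2}\alpha(t)^{1/2}$, where the constant depends also on bounds for the support and the derivatives of $w_0$.
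\end{lemma}

\begin{proof}
Differencing, followed by Poisson summation in $m$, gives
\[
\abs{S(t)}^2\le\sum_{\abs x_R\ll1}\Big\lvert\sum_mw(m+x)\overline{w(m)}e(tm\cdot Ax)\Big\rvert
\ll V\sum_{v\in\Z^{2d}}(1+\norm v_t)^{-2d-1}.
\]
Now apply \eqref{eq:N}.
\end{proof}

The same differencing gives the familiar bounds
\begin{equation}\label{eq:GI}
\begin{aligned}
\abs{G(a/b)}^2&\le b^{-d}\,\#\{x\bmod b:Ax\equiv0\bmod b\},\\
\abs{I(\xi)}&\ll V\prod_i(1+\abs{\xi q_i})^{-1/2}.
\end{aligned}
\end{equation}
Here $(a,b)=1$, and the $q_i$ are the eigenvalues of $Q$ with respect to $\abs\cdot_R$, or to any comparable Euclidean norm.

\begin{lemma}\label{lem:drop}
Let $\alpha^-$ be the height function obtained by deleting the last variable, with $\alpha^-=1$ if $d=1$. If $R_d<\sqrt P$, then $\alpha(t)\ll P^C\alpha^-(t)$.
\end{lemma}

\begin{proof}
Among the vectors counted by $\calN(t,1)$ there are $O(\sqrt P)$ values of $x_d$, and the other coordinates determine $y_d$ up to three choices. Subtract two such vectors with the same $x_d$, and delete the coordinates $x_d$ and $y_d$. The result has norm at most $2$ in the system with $d-1$ variables. So $\calN(t,1)\ll\sqrt P\,\calN^-(t,2)$, and \eqref{eq:N} applies.
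\end{proof}

\subsection{The Dominant Subspace}
Let $k=k(t)$ be the largest index at which the maximum in \eqref{eq:alpha} is attained, and suppose that $k\ge1$. Comparing with the indices $k\pm1$, and using $\lambda_{d+1}\ge1=\tau_{d+1}$ if $k=d$, we find
\begin{equation}\label{eq:gap}
\lambda_k\le\tau_k<1,\qquad\lambda_{k+1}\ge\tau_{k+1}\ge\Omega\lambda_k .
\end{equation}
The vectors realizing $\lambda_1,\dots,\lambda_k$ therefore span a well-defined isotropic subspace $W=W(t)$ of $\Q^{2d}$, which we call \emph{dominant}. Every integer vector outside $W$ has norm at least $\lambda_{k+1}$. Write $W_\Z$ for the lattice of integer points of $W$, and similarly for other subspaces. Minkowski's second theorem gives
\begin{equation}\label{eq:alphaW}
\alpha(t)\asymp\tau_1\cdots\tau_k/\det W_\Z .
\end{equation}

A subspace $W$ is determined by the triple $(U,Y,\varphi)$, where
\[
U=\{x:(x,y)\in W\text{ for some }y\},\qquad Y=\{y:(0,y)\in W\},
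\]
and $\varphi\colon U\to\Q^d/Y$ sends $x$ to the class of any $y$ with $(x,y)\in W$. Isotropy implies $x\cdot y=0$ for $x\in U$ and $y\in Y$. Let $\bar A\colon U\to\Q^d/Y$ be the map induced by $A$. It sends $U_\Z$ into the lattice $L=\Z^d/Y_\Z$. We call
\[
\ell=\dim U-\dim Y=k-2\dim Y
\]
the \emph{excess} of $W$.

\begin{definition}
Let $k(t)\ge1$. We say that $t$ is \emph{null} if $\bar A=0$. It is \emph{coupled} to the reduced fraction $a/b$ if $\bar A\ne0$ and $\varphi=\frac ab\bar A$. It is \emph{free} if $\varphi$ and $\bar A$ are linearly independent.
\end{definition}

Replacing $t$ by $t+1$ replaces $\varphi$ by $\varphi+\bar A$, so the three types are periodic.

The determinant of $W_\Z$ is $\det Y_\Z$, taken for $\abs\cdot_*$, times the determinant of the projection of $W_\Z$ to $U$, taken for the quotient norm. This quotient norm is at least $\abs\cdot_R$. Since all $R_i\ge1$, we have $\det Y_\Z\ge1$, and a shortest non-zero vector $(x,y)$ of $W_\Z$ has $x\neq0$. If $t$ is null, then $Ax\in Y$, and so
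\begin{equation}\label{eq:null}
Q[x]=0,\qquad0<\abs x_R<1 .
\end{equation}

Now let $t=a/b+\xi$ be coupled to $a/b$. The quotient norm $\nu$ on $U\otimes\R$ is then given by
\begin{equation}\label{eq:nu}
\nu(x)^2=\abs x_R^2+\xi^2\dist_*(Ax,Y\otimes\R)^2 .
\end{equation}
For $c\ge1$ put $\Gamma_c=\{x\in U_\Z:\bar Ax\in cL\}$. Determinants of these lattices are taken for $\nu$.

\begin{lemma}\label{lem:coupled}
Let $t=a/b+\xi$ be coupled to $a/b$.
\begin{enumerate}[(i)]
\item We have $\alpha(t)\ll(\det Y_\Z\cdot\det\Gamma_b)^{-1}$, and $\Gamma_b$ contains a point with $0<\nu(x)<1$.
\item We have $\abs{\xi A[x]}\le\nu(x)^2$ on $U\otimes\R$, and $c\mid x'\cdot Ax$ for all $x,x'\in\Gamma_c$.
\item If $(g,f)=1$, and $A$ has corank at most $z$ modulo each prime factor of $f$, then $[\Gamma_g:\Gamma_{gf}]\ge f^{\ell-z}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The projection of $W_\Z$ to $U$ is $\{x\in U_\Z:\varphi(x)\in L\}=\Gamma_b$. With \eqref{eq:alphaW} this proves (i).

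Since $U$ is orthogonal to $Y$, we have $\abs{A[x]}\le\abs x_R\dist_*(Ax,Y\otimes\R)$, and $x'\cdot Ax$ depends only on the class of $Ax$ in $L$. This proves (ii).

By the Chinese remainder theorem, the index in (iii) is the order of the image of $U_\Z$ in $L/fL$. Let $p$ be a prime factor of $f$. Modulo $p$, the inclusion $U_\Z\to\Z^d$ is injective, $A$ has a kernel of dimension at most $z$, and $\Z^d\to L$ has a kernel of dimension $\dim Y$. So $\bar A$ has rank at least $\ell-z$ modulo $p$, and (iii) follows.
\end{proof}

\section{Averaging over Hecke Correspondences}\label{sec:hecke}
\noindent Let $\varrho\ge\max(4,d/2)$ be a real number. Put
\begin{equation}\label{eq:psi}
\gamma=2/\varrho\le1/2,\qquad\psi(t)=\alpha(t)^{1/2}V^{\gamma-1/2}.
\end{equation}
Lemma \ref{lem:weyl} then reads
\begin{equation}\label{eq:Spsi}
\abs{S(t)}\ll P^CV^{1-\gamma}\psi(t).
\end{equation}
The \emph{exceptional set} $\calE$ consists of the null points $t$ and of the coupled points with excess $\ell>\varrho$. Integrals over periodic sets are taken over one period. The next proposition shows that, outside $\calE$, the mean of $\psi$ hardly grows with the box.

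\begin{proposition}\label{prop:hecke}
Suppose that $R_d\ge\sqrt P$, and let $\psi'$ be the function \eqref{eq:psi} for the box $R'=R/\sqrt P$. Let $\calT,\calT'\subset\R$ be measurable sets of period $1$ such that $pt\in\calT'$ for all $t\in\calT\setminus\calE$ and all primes $p\in(P,2P]$. Then
\[
\int_{\calT\setminus\calE}\psi(t)\dif t\ll1+(\log P)\int_{\calT'}\psi'(\theta)\dif\theta .
\]
\end{proposition}

We mark quantities belonging to $R'$ with a dash. We first follow the dominant subspace from $t$ to $pt$.

\begin{lemma}\label{lem:transport}
Let $k=k(t)\ge1$ and $W(t)=(U,Y,\varphi)$. Let $p\in(P,2P]$ be prime, and write $pt=\theta+a$ with $a\in\Z$. Then the minima at $\theta$ satisfy $\lambda_k'<\lambda_{k+1}'$, and the first $k$ of them are realized in the subspace
\[
W'=(U,Y,p\varphi-a\bar A).
\]
Moreover $\alpha(t)\ll P^{\ell/2}\alpha'(\theta)$.
\end{lemma}

\begin{proof}
Let $T(x,y)=(x,py-aAx)$, so that $W'=TW$. Since $py-aAx-\theta Ax=p(y-tAx)$, we have
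\[
\sqrt P\,\norm v_t\le\norm{Tv}'_\theta\le2\sqrt P\,\norm v_t,\qquad p\Z^{2d}\subset T\Z^{2d}\subset\Z^{2d}.
\]
So $W'$ contains $k$ independent integer vectors of norm at most $2\sqrt P\lambda_k$. If $v'$ is an integer vector outside $W'$, then $pv'=Tv$ for an integer vector $v$ outside $W$. By \eqref{eq:gap},
\[
\norm{v'}'_\theta\ge\frac{\lambda_{k+1}}{2\sqrt P}\ge\frac{\Omega\lambda_k}{2\sqrt P}>2\sqrt P\lambda_k .
\]
This proves the first assertion.

The vectors of $TW_\Z$ with $x=0$ form the lattice $pY_\Z$, while those of $W'_\Z$ form $Y_\Z$. Hence $[W'_\Z:TW_\Z]\ge p^{\dim Y}$, and
\[
\lambda_1'\cdots\lambda_k'\ll\det W'_\Z\ll P^{k/2-\dim Y}\det W_\Z=P^{\ell/2}\det W_\Z .
\]
The last assertion now follows from \eqref{eq:alpha} and \eqref{eq:alphaW}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hecke}]
If $k(t)=0$, then $\psi(t)\le1$. Let $\calT_1$ be the set of $t\in[0,1)\cap(\calT\setminus\calE)$ with $k(t)\ge1$. For $t\in\calT_1$, the space $W(t)$ is spanned by integer vectors with coordinates $O(X^2)$. So $U_\Z$ and $L$ have bases in which the matrices of $\varphi$ and $\bar A$ have entries with numerators and denominators at most $X^C$. The same holds for the spaces $W'$ below.

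Call a prime $p\in(P,2P]$ \emph{good} for $t$ if $\varphi$ is $p$-integral and $\bar A\not\equiv0\pmod p$. Since $\bar A\ne0$ and $P=X^\eta$, all but $O(1)$ of these primes are good. By Lemma \ref{lem:transport},
\[
\alpha(t)^{1/2}\ll\frac{\log P}P\sum_{p\text{ good for }t}P^{\ell/4}\alpha'(pt)^{1/2}.
\]
We integrate over $\calT_1$ and substitute $t=(\theta+a)/p$, with $0\le\theta<1$ and $0\le a<p$. This gives
\begin{equation}\label{eq:subst}
\int_{\calT_1}\alpha(t)^{1/2}\dif t\ll\frac{\log P}{P^2}\int_{\calT'}\alpha'(\theta)^{1/2}\sum_{(p,a)}P^{\ell/4}\dif\theta .
\end{equation}
The sum is over the pairs $(p,a)$ for which $t=(\theta+a)/p$ lies in $\calT_1$ and $p$ is good for $t$, and $\ell$ is the excess of $W(t)$.

Fix $\theta$ and $k$, and consider the pairs with $k(t)=k$. By Lemma \ref{lem:transport} they all lead to the same subspace $W'=(U,Y,\varphi')$, namely the one belonging to the first $k$ minima at $\theta$. In particular they have the same $\bar A$ and the same $\ell$. Each of them satisfies
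\begin{equation}\label{eq:cong}
\varphi'+a\bar A=p\varphi\equiv0\pmod p .
\end{equation}
As $\bar A\not\equiv0\pmod p$, there is at most one $a$ for each $p$. There are now two cases.

Suppose that $\varphi'$ and $\bar A$ are linearly independent. Regard them as two vectors, and fix a non-zero $2\times2$ minor of this pair. By \eqref{eq:cong}, $p$ divides its numerator. So there are $O(1)$ pairs $(p,a)$. Since $\ell\le d\le2\varrho$, they contribute
\[
\ll P^{d/4}\le P^{2+d/4-d/\varrho}
\]
to the sum in \eqref{eq:subst}.

Suppose that $\varphi'$ is a multiple of $\bar A$. Then the points $t$ are coupled, and $\ell\le\varrho$ because $t\notin\calE$. There are $O(P)$ pairs, and they contribute
\[
\ll P^{1+\ell/4}\le P^{2+\ell(1/4-1/\varrho)}\le P^{2+d/4-d/\varrho}.
\]

Finally $P^{d/4-d/\varrho}=(V/V')^{1/2-\gamma}$. Multiplying \eqref{eq:subst} by $V^{\gamma-1/2}$ completes the proof.
\end{proof}

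\section{Extremal Forms and the Major Arcs}\label{sec:extremal}
\noindent We restate Theorem \ref{thm:main} in a form suited to induction. Fix an integer $\varrho\ge4$ and let $\gamma=2/\varrho$.

\begin{definition}
Let $\Lambda$ be a lattice with Euclidean norm $\abs\cdot$, let $Q$ be a quadratic form whose bilinear form is integral on $\Lambda$, and let $N\ge1$. The triple $(\Lambda,Q,N)$ is \emph{admissible} if $\iota(Q)\le\varrho$, if $\abs{Q[x]}\le N\abs x^2$ on $\Lambda\otimes\R$, and if $Q[m]\ne0$ for all $m\in\Lambda$ with $0<\abs m\le1$. We write $v(\Lambda)=1/\det\Lambda$.
\end{definition}

\begin{proposition}\label{prop:adm}
For $0<\eps\le1$, every admissible triple of rank $d$ satisfies
\[
v(\Lambda)^\gamma\ll_{d,\varrho,\eps}N^{1+\eps}.
\]
\end{proposition}

This implies Theorem \ref{thm:main}. Indeed, by John's theorem $K$ contains a centred ellipsoid of volume $\gg\vol(K)$, which we take as the unit ball. If $K$ contains no non-trivial zero, then $(\Z^d,Q,N)$ is admissible and $v(\Z^d)\gg\vol(K)$.

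We prove Proposition \ref{prop:adm} by induction on $d$, the case $d=0$ being trivial. Note that $\iota$ does not increase when a form is restricted to a subspace.

Let $c(M)$ be the supremum of $v(\Lambda)^\gamma N^{-1-\eps}$ over the admissible triples of rank $d$ with $N\le M$. For such a triple the ball of radius $1/(2\sqrt N)$ contains no non-zero lattice point, so $v(\Lambda)\ll N^{d/2}$ and $c(M)$ is finite. Suppose that $c(M)$ is unbounded. For each $M$ choose a triple whose ratio is at least $2^{-\eps/2}c(M)$. These ratios tend to infinity, and therefore so does $N$. Thus it suffices to refute the following.

\begin{assumption}\label{ass}
Proposition \ref{prop:adm} holds in all ranks less than $d$, for all exponents. The triple $(\Lambda,Q,N)$ is admissible of rank $d$, and
\[
v(\Lambda)^\gamma=C_0N^{1+\eps},
\]
where $C_0$ and $N$ are sufficiently large in terms of $d$, $\varrho$ and $\eps$. Every admissible triple $(\Lambda_1,Q_1,N_1)$ of rank $d$ with $N_1\le N$ satisfies
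\begin{equation}\label{eq:extremal}
v(\Lambda_1)^\gamma\le2^{\eps/2}C_0N_1^{1+\eps}.
\end{equation}
\end{assumption}

This assumption is in force until the end of Section \ref{sec:iteration}. Implied constants may depend on $d$, $\varrho$, $\eps$ and $\eta$, but not on $C_0$. The number $\eta$ will be small in terms of $d$ and $\eps$.

\subsection{Local Consequences of Extremality}
For a prime $p$, take a Jordan splitting of $Q$ on $\Lambda\otimes\Z_p$; see \cite[Chapter 8]{Cas78}. Let $\Lambda_0$ be its unimodular component and $\Lambda_p$ its $p$-modular component.

\begin{lemma}\label{lem:local}
\begin{enumerate}[(i)]
\item At least $\varrho+1$ eigenvalues of $Q$ with respect to $\abs\cdot$ exceed $N/2$ in absolute value, and both signs occur among them.
\item If $p^2\le N$, then $\Lambda_0$ has rank at least $3$, and $\Lambda_0\perp\Lambda_p$ has rank at least $5$.
\end{enumerate}
\end{lemma}

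\begin{proof}
By \eqref{eq:extremal}, there is no admissible triple $(\Lambda_1,Q_1,N/f)$ of rank $d$ with $2\le f\le N$ and $v(\Lambda_1)^\gamma\ge v(\Lambda)^\gamma/f$.

If at most $\varrho$ eigenvalues exceeded $N/2$ in absolute value, we could multiply the norm by $\sqrt2$ on their eigenspaces. This would give such a triple with $f=2$. Both signs occur because $\iota(Q)\le\varrho$.

If $\Lambda_0$ had rank at most $2$, replacing it by $p\Lambda_0$ would give a sublattice of index at most $p^2$ on which $Q/p$ is integral. If $\Lambda_0\perp\Lambda_p$ had rank at most $4$, multiplying it by $p$ would give a sublattice of index at most $p^4$ on which $Q/p^2$ is integral. Since $\gamma\le1/2$, we would obtain a forbidden triple with $f=p$ or $f=p^2$.
\end{proof}

Identify $\Lambda$ with $\Z^d$ by means of a Minkowski reduced basis $u_1,\dots,u_d$, and put $R_i=1/(\sqrt d\,\abs{u_i})$. Then $R_1\ge\dots\ge R_d$ and
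\begin{equation}\label{eq:reduced}
\abs x\le\abs x_R\ll\abs x,\qquad V\asymp v(\Lambda).
\end{equation}
The induction hypothesis, applied to the span of $u_1,\dots,u_{d-1}$, gives $(V/R_d)^\gamma\ll N^{1+\eps/2}$. As $C_0$ is large and $\gamma\le1/2$, it follows that $R_d\ge N^\eps$. Also $1\le\abs{Q[u_1]}\le N\abs{u_1}^2$, so $R_1\le\sqrt N$. The entries of $A=2Q$ are at most $2N\abs{u_i}\abs{u_j}\le N$ in absolute value. We may therefore use Sections \ref{sec:weyl} and \ref{sec:hecke} with $X=N$.

Let $w(x)$ be a fixed smooth non-negative function of $\abs x$ that equals $1$ for $\abs x\le1/2$ and vanishes for $\abs x\ge1$. By \eqref{eq:reduced}, Lemma \ref{lem:weyl} applies to $w$ with a uniform constant. Admissibility means that only $m=0$ is counted by the integral of $S$, so
\begin{equation}\label{eq:one}
\int_0^1S(t)\dif t=1 .
\end{equation}

\subsection{Contribution of the Major Arcs}
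Put $B=N^{\eps/4}$. Let $\mathfrak M$ be the union of the disjoint intervals $\abs{t-a/b}\le B/(bN)$ with $b\le B$ and $(a,b)=1$.

\begin{lemma}\label{lem:major}
We have $\int_{\mathfrak M}S(t)\dif t\gg V/(N\log N)$.
\end{lemma}

\begin{proof}
The partial derivatives of $w(x)e(\xi Q[x])$ are $O((1+\abs\xi N)/R_d)$. Summing over residue classes modulo $b$, we obtain on $\mathfrak M$
\[
S(a/b+\xi)=G(a/b)I(\xi)+O(VB/R_d).
\]
The measure of $\mathfrak M$ is $O(B^2/N)$ and $R_d\ge B^4$, so the error contributes $O(V/(NB))$.

By \eqref{eq:GI} and Lemma \ref{lem:local}(i), $I(\xi)\ll V(1+\abs\xi N)^{-5/2}$. Hence $\mathfrak J(0)\ll V/N$ and
\[
\int_{\abs\xi\le B/(bN)}I(\xi)\dif\xi=\mathfrak J(0)+O\big((b/B)^{3/2}V/N\big).
\]
Since $I$ is integrable, $\mathfrak J(0)$ is the limit of $(2\delta)^{-1}\int_{\abs Q<\delta}w$ as $\delta\to0$. In suitable orthonormal coordinates we have
\[
Q/N=\mu_1z_1^2-\mu_2z_2^2+\sum_{i\ge3}\mu_iz_i^2,\qquad \tfrac12\le\mu_1,\mu_2\le1,\quad\abs{\mu_i}\le1 .
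\]
Let $1/8\le z_2\le1/4$ and $\sum_{i\ge3}z_i^2\le10^{-4}$. Then $Q=0$ has a solution $z_1$ with $\abs z<1/2$, at which $\partial Q/\partial z_1\asymp N$. Therefore $\mathfrak J(0)\gg V/N$.

Let $g(b)=\sum_{(a,b)=1}G(a/b)$, which is multiplicative. Let $\Delta\ll N^5$ be the absolute value of a non-zero $5\times5$ minor of $A$. By \eqref{eq:GI} and Lemma \ref{lem:local}(ii), for $p\le B$ and $j\ge1$,
\[
g(p^j)\ll p^{1-3j/2},\qquad\text{and}\qquad\abs{g(p^j)}\le p^{-3j/2}\quad\text{if } p\nmid\Delta .
\]
So the sum of $b^{1/4}\abs{g(b)}$, over all $b$ with no prime factor greater than $B$, is $O(C^{\omega(\Delta)})=O(N^\eta)$. Here $\omega$ counts prime factors. It follows that
\begin{equation}\label{eq:majorsum}
\int_{\mathfrak M}S(t)\dif t=\mathfrak J(0)\prod_{p\le B}\sigma_p+O\big(N^\eta B^{-1/4}V/N\big),
\end{equation}
where $\sigma_p=\sum_{j\ge0}g(p^j)$ is the $p$-adic density of the zeros of $Q$.

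Let $p\le B$ be odd. Then $Q$ splits off a unimodular ternary form over $\Z_p$. Such a form takes each value modulo $p$ at no fewer than $p^2-p$ non-zero points. By Hensel's lemma, $\sigma_p\ge1-1/p$.

For $p=2$, the lattice $\Lambda_0\perp\Lambda_2$ has rank at least $5$, so it contains a primitive zero $x_0$. The gradient $Ax_0$ is not divisible by $8$. Hensel's lemma, applied to $Q[x_0+8z]=8z\cdot Ax_0+64Q[z]$, gives $\sigma_2\ge8^{-d}$.

The product in \eqref{eq:majorsum} is therefore $\gg1/\log N$. The lemma follows if $\eta<\eps/16$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: Iteration on the Minor Arcs}\label{sec:iteration}
\noindent Write $\norm\cdot_\Z$ for the distance to the nearest integer. For $h\ge0$ put
\[
\calT^{(h)}=\{t:\norm{bt}_\Z>B/N\text{ for all }1\le b\le B(2P)^{-h}\}.
\]
Then $\calT^{(0)}$ is the complement of $\mathfrak M$, and $p\calT^{(h)}\subset\calT^{(h+1)}$ for $p\le2P$.

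By the \emph{stage} $(d',h)$ we mean the restriction of $Q$ to the first $d'$ variables, together with the box $P^{-h/2}(R_1,\dots,R_{d'})$. We only use stages in which all sides are at least $1$, so that $h\le1/\eta$. If the restricted form has $r'$ positive, $s'$ negative and $z$ zero eigenvalues, then $r'+z\le\varrho$ and $s'+z\le\varrho$. Hence
\begin{equation}\label{eq:nullity}
d'+z\le2\varrho .
\end{equation}
In particular, Section \ref{sec:hecke} applies at every stage.

\subsection{Contribution of the Coupled Points}

\begin{lemma}\label{lem:exc}
At every stage $(d',h)$ with $d'\ge1$, the function $\psi$ and the set $\calE$ of that stage satisfy
\[
\int_{\calT^{(h)}\cap\calE}\psi(t)\dif t\ll N^{C\eta}C_0(N/B)^\eps .
\]
\end{lemma}

\begin{proof}
In this proof $A$, $R$ and $V$ belong to the given stage. By \eqref{eq:null} and admissibility there are no null points. So each $t\in\calT^{(h)}\cap\calE$ is coupled to a fraction $a/b$ and has $\ell\ge\varrho+1$. Write $t=a/b+\xi$ and
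\[
Z=\min(2NP^{-h},\abs\xi^{-1}).
\]
By \eqref{eq:reduced}, \eqref{eq:nu} and Lemma \ref{lem:coupled}(ii), we have $\abs x\le\nu(x)$ and $\abs{A[x]}\le Z\nu(x)^2$ on $U\otimes\R$.

Let $\Gamma$ be a lattice between $\Gamma_b$ and $U_\Z$ on which the bilinear form $A$ is divisible by $c$. At the point given by Lemma \ref{lem:coupled}(i), $A[x]$ is a non-zero multiple of $c$, so $c\le Z$. Therefore
\begin{equation}\label{eq:sub}
(\Gamma,A/c,Z/c)\text{ is admissible for the norm }\nu .
\end{equation}
Since $\nu\ge\abs\cdot_R$ and all sides are at least $1$, we also have $v(\Gamma)\le V$.

Taking $\Gamma=\Gamma_b$ shows that $b\le Z\le2N$. As $t\in\calT^{(h)}$, either $b>B(2P)^{-h}$ or $b\abs\xi>B/N$. In both cases
\begin{equation}\label{eq:saving}
Z/b\le2^{h+1}N/B\le N .
\end{equation}

Let $z$ be the nullity of $A$, and let $\Delta\ll N^d$ be the absolute value of a non-zero minor of $A$ of order $d'-z$. Write $b=gf$, where $g\mid\Delta^\infty$ and $(f,\Delta)=1$. We have
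\begin{equation}\label{eq:rankin}
\sum_{g\mid\Delta^\infty}g^{-\eta}=\prod_{p\mid\Delta}(1-p^{-\eta})^{-1}\ll\Delta^\eta ,
\end{equation}
so $g$ takes $O(N^{C\eta})$ values. Sort the points $t$ according to the value of $g$, the dyadic ranges of $f$ and $Z$, and whether or not $Y=0$. There are $O(N^{C\eta})$ classes. Since $\abs\xi\le1/Z$, each class has measure
\begin{equation}\label{eq:measure}
\ll gf^2/Z .
\end{equation}

\emph{The case $Y=0$.} Let $p$ be a prime factor of $f$. Then $\Z_p^{d'}$ is the direct sum of the kernel of $A$ and a lattice on which $A$ is unimodular. Every $x\in\Gamma_b$ has $Ax\equiv0\pmod f$, so its component in the second summand is divisible by $f$. Hence the form $A$ is divisible by $c=gf^2$ on $\Gamma_b$. We apply \eqref{eq:extremal} to the triple \eqref{eq:sub} if its rank is $d$, and the induction hypothesis otherwise. With Lemma \ref{lem:coupled}(i) this gives
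\[
\psi(t)\ll v(\Gamma_b)^{1/2}V^{\gamma-1/2}\le v(\Gamma_b)^\gamma\ll C_0\Big(\frac Z{gf^2}\Big)^{1+\eps}.
\]
By \eqref{eq:measure} and \eqref{eq:saving}, the class contributes $O(C_0(N/B)^\eps)$.

\emph{The case $Y\ne0$.} Now $d'\ge k=\ell+2\dim Y\ge\varrho+3$. By \eqref{eq:nullity} we have $z\le\varrho-3$, and so $\ell-z\ge4$. Lemma \ref{lem:coupled}(iii) gives $v(\Gamma_g)\ge f^4v(\Gamma_b)$. The lattice $\Gamma_g$ has rank less than $d$, because $U$ is orthogonal to $Y$. We apply the induction hypothesis, with exponent $\eta$, to $(\Gamma_g,A/g,Z/g)$ and find
\[
\psi(t)\ll f^{-2}v(\Gamma_g)^{1/2}V^{\gamma-1/2}\le f^{-2}v(\Gamma_g)^\gamma\ll f^{-2}(Z/g)^{1+\eta}.
\]
By \eqref{eq:measure}, the class contributes $O(N^\eta)$. As $C_0(N/B)^\eps\ge1$, summing over the classes proves the lemma.
\end{proof}

\subsection{Shrinking the Box and Reducing Variables}

\begin{proof}[Proof of Proposition \ref{prop:adm} and Theorem \ref{thm:main}]
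Let $F(d',h)$ be the integral over $\calT^{(h)}$ of the function $\psi$ at the stage $(d',h)$. We have $F(0,h)\le1$. If the shortest side at this stage is at least $\sqrt P$, then Proposition \ref{prop:hecke} and Lemma \ref{lem:exc} give
\[
F(d',h)\ll N^{C\eta}C_0(N/B)^\eps+(\log N)F(d',h+1).
\]
Otherwise Lemma \ref{lem:drop} gives $F(d',h)\ll P^CF(d'-1,h)$.

Starting from $(d,0)$, we reach $d'=0$ after at most $1/\eta$ steps of the first kind and $d$ steps of the second. Hence $F(d,0)\ll N^{C\eta}C_0(N/B)^\eps$, where $C$ still depends on $d$ only. By \eqref{eq:Spsi} and the relation $V^\gamma\asymp C_0N^{1+\eps}$,
\[
\int_{\calT^{(0)}}\abs{S(t)}\dif t\ll N^{C\eta}V^{1-\gamma}C_0(N/B)^\eps\ll N^{C\eta-\eps^2/4}\,\frac VN .
\]
Choose $\eta$ so that $C\eta<\eps^2/8$. Then \eqref{eq:one} and Lemma \ref{lem:major} give $V\ll N\log N$. But $V\gg N^{1/\gamma}\ge N^2$. For large $N$ this is a contradiction, so Assumption \ref{ass} cannot hold.
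\end{proof}

\section{Proof of Theorem \ref{thm:count}: Counting Representations}
\noindent Let $Q$ be as in Theorem \ref{thm:count}. We use Sections \ref{sec:weyl} and \ref{sec:hecke} with all sides equal, with $\varrho=\max(4,d/2)$, and with $X$ a large constant multiple of $HR$. Then
\[
V^{1-\gamma}=R^{\max(d/2,\,d-4)} .
\]
Implied constants may now depend on $c_0$ and $w_0$. Put $\kappa=\Omega^{-d-1}$ and
\[
\calT(R)=\{t:\norm{bt}_\Z>\kappa/(HR)\text{ for all }1\le b\le\kappa R\}.
\]
For $t=a/b+\xi$ write $\sigma=1+\abs\xi HR^2$. Write also $b=gf$, where $g\mid(\det A)^\infty$ and $(f,\det A)=1$. If $b>\kappa R$ or $b\abs\xi>\kappa/(HR)$, then $b\sigma\ge\kappa R$. In that case, for $5\le\ell\le d$,
\begin{equation}\label{eq:Phi}
g\sigma\Big(\frac R{b\sigma}\Big)^{\ell/2}\le\kappa^{-d/2}\,\Phi(b,\xi),\qquad\text{where}\quad\Phi(b,\xi)=g\sigma\Big(\frac R{b\sigma}\Big)^{2+\eta}.
\end{equation}
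By \eqref{eq:rankin} with $\Delta=\abs{\det A}$,
\begin{equation}\label{eq:Phisum}
\sum_{b\ge1}b\int_\R\Phi(b,\xi)\dif\xi=\frac{2R^\eta}H\sum_{g,f}g^{-\eta}f^{-1-\eta}\int_1^\infty\sigma^{-1-\eta}\dif\sigma\ll X^{C\eta}.
\end{equation}

\begin{lemma}\label{lem:cube}
We have $\int_{\calT(R)}\psi(t)\dif t\ll X^{C\eta}$.
\end{lemma}

\begin{proof}
We first bound the integral over $\calT(R)\cap\calE$. If $t$ were null, then $AU\subset Y$, and so $\dim U\le\dim Y$. This would give $\det W_\Z\ge R^{\dim Y-\dim U}\ge1$, contrary to \eqref{eq:gap}. So each $t\in\calE$ is coupled to some $a/b$ and has $\ell\ge5$.

Consider the $x\in U\otimes\R$ for which $Ax$ is orthogonal to $Y$ and which lie in the span of the eigenvectors with eigenvalues of absolute value at least $c_0H$. They form a subspace of dimension at least $\ell-2$, on which $\nu(x)\gg\sigma\abs x_R$. By the minimax principle,
\[
\det\Gamma_b\gg\sigma^{\ell-2}R^{-\dim U}[U_\Z:\Gamma_b].
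\]
Lemma \ref{lem:coupled}(iii) gives $[\Gamma_g:\Gamma_b]\ge f^\ell$. Its proof, applied to the matrix $Q=A/2$ and the modulus $g/(g,2)$, gives $[U_\Z:\Gamma_g]\gg g^{\ell-2}$. Also $\det Y_\Z\ge R^{\dim Y}$. By Lemma \ref{lem:coupled}(i),
\[
\psi(t)\le\alpha(t)^{1/2}\ll g\sigma\Big(\frac R{b\sigma}\Big)^{\ell/2}.
\]
For $t\in\calT(R)$ we may apply \eqref{eq:Phi}. Then \eqref{eq:Phisum} shows that
\begin{equation}\label{eq:cubeexc}
\int_{\calT(R)\cap\calE}\psi(t)\dif t\ll X^{C\eta}.
\end{equation}

Next let $R\ge\sqrt P$, and suppose that $pt\notin\calT(R/\sqrt P)$ for some $p\le2P$. Then there are integers $a$ and $1\le b\le2\kappa\sqrt PR$ with $\abs{bt-a}\le\kappa\sqrt P/(HR)$. Let $u$ run through the standard basis of $\Z^d$. The $d$ vectors $(bu,aAu)$ have norm $O(\kappa\sqrt P)$ at $t$, which is less than $\tau_1$. So $k(t)=d$, and $W(t)$ is the graph of $\frac abA$. Its excess is $d>\varrho$, and so $t\in\calE$.

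Proposition \ref{prop:hecke} therefore applies with $\calT=\calT(R)$ and $\calT'=\calT(R/\sqrt P)$. Together with \eqref{eq:cubeexc} it gives
\[
\int_{\calT(R)}\psi\ll X^{C\eta}+(\log X)\int_{\calT(R/\sqrt P)}\psi' .
\]
This holds for all smaller sides too, with the same $X$. After at most $2/\eta$ steps the side is less than $\sqrt P$, and then $\psi\ll P^C$ by \eqref{eq:N}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
The left side of \eqref{eq:count} is $\int_0^1S(t)e(-nt)\dif t$. By \eqref{eq:Spsi} and Lemma \ref{lem:cube}, the set $\calT(R)$ contributes $O(X^{C\eta}V^{1-\gamma})$.

The complement of $\calT(R)$ is the disjoint union of the intervals $t=a/b+\xi$ with $(a,b)=1$, $b\le\kappa R$ and $b\abs\xi\le\kappa/(HR)$. On such an interval we apply Poisson summation in the residue classes modulo $b$. The zero frequency gives $G(a/b)I(\xi)$. The frequency $y\in\Z^d\setminus\{0\}$ gives at most
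\[
R^d\Big\lvert\int w_0(u)\,e(\xi R^2Q[u]-Ry\cdot u/b)\dif u\Big\rvert\ll_MR^d(\kappa/\norm y)^M
\]
for any $M$. This follows by repeated integration by parts, because $\abs\xi HR^2\le\kappa R/b$ and $R/b\ge1/\kappa$. Since $\kappa\le X^{-\eta}$, the non-zero frequencies contribute $O(1)$ in total.

It remains to extend the sum and the integral of $G(a/b)I(\xi)e(-nt)$ to all $b$ and all $\xi$, which produces $\mathfrak S(n)\mathfrak J(n)$. By \eqref{eq:GI} and the hypotheses on $Q$,
\[
G(a/b)I(\xi)\ll gb^{-d/2}\cdot R^d\sigma^{1-d/2}=R^{d/2}g\sigma\Big(\frac R{b\sigma}\Big)^{d/2}.
\]
By \eqref{eq:Phi} and \eqref{eq:Phisum}, the added terms contribute $O(X^{C\eta}R^{d/2})$. We finish by choosing $\eta$ with $C\eta\le\eps$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pos}]
We have $D\asymp H^d$. Put $R=\sqrt{n/H}$, and let $w_0\ge0$ equal $1$ on the ball of radius $2/\sqrt{c_0}$. Then $\mathfrak J(n)\asymp R^{d-2}/H$.

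The local factor of $\mathfrak S(n)$ at $p\nmid2D$ is $1+O(p^{-3/2})$. At every odd prime it is at least $1-1/p$, as in the proof of Lemma \ref{lem:major}. Over $\Z_2$ the form is unimodular of rank at least $5$, so it splits off the plane $2x_1x_2$. As $n$ is represented modulo $2$, it has a primitive $2$-adic representation, and by Hensel's lemma the factor at $2$ is $\gg1$. Hence $\mathfrak S(n)\gg_\delta D^{-\delta}$ for every $\delta>0$.

The main term in \eqref{eq:count} therefore exceeds the error term once $R^{\min(2,\,d/2-2)}$ is at least a large constant times $H^{1+\delta}$. For small $\delta$ this follows from the stated condition on $n=HR^2$.
\end{proof}

\end{document}
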